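\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\init}{\mathrm{init}}
\newcommand{\Dec}{\textsf{decrease}}
\newcommand{\Grad}{\textsf{gradient}}
\newcommand{\Fail}{\textsf{failure}}
\newcommand{\Viol}{\textsf{violation}}

\title{Parameter-free accelerated gradient descent\\ with optimal dependence on accuracy and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic first-order method that finds a point with gradient norm at most $\eps$ for a nonconvex function on $\R^d$ with a Lipschitz gradient. It uses $O(\min\{\eps^{-7/4},d^{1/3}\eps^{-3/2}\})$ function and gradient evaluations if the Hessian is Lipschitz, and $O(\min\{\eps^{-5/3},d^{1/2}\eps^{-4/3}\})$ if the third derivative is Lipschitz. Analogous bounds hold when either derivative is only H\"older continuous. The method is told neither the order of smoothness, nor any problem constant, nor $\eps$, and the bounds have no logarithmic factor. We also show that no deterministic method is better by more than a constant factor once $d$ exceeds a constant times $\log^2(1/\eps)$. The main new tool is a set of twenty function evaluations that turns any substantial error of an old Hessian approximation into a large decrease of the objective.
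\end{abstract}

\section{Introduction}
We consider the problem
\[
\min_{x\in\R^d} f(x),
\]
where $f$ is twice continuously differentiable, $f(x_\init)-\inf f\le\Delta$ at a given point $x_\init$, and the following holds.

\begin{assumption}\label{asm}
There are $L,H>0$ and $q\in(1,3]$ such that, for all $x,y\in\R^d$,
\begin{enumerate}
\item[(a)] $\|\nabla^2f(x)\|\le L$;
\item[(b)] $\|\nabla^2f(x)-\nabla^2f(y)\|\le H\|x-y\|^{q-1}$ if $q\le2$, and $\|\nabla^3f(x)-\nabla^3f(y)\|\le H\|x-y\|^{q-2}$ if $q>2$.
\end{enumerate}
\end{assumption}

A \emph{query} returns $f(x)$ and $\nabla f(x)$. The goal is an $\eps$-stationary point, that is, a point with $\|\nabla f(x)\|\le\eps$. Marumo and Takeda~\cite{MT} showed that for $q=2$ this takes $O(\eps^{-7/4})$ queries even when $L$, $H$ and $\eps$ are unknown. The exponent $7/4$ is now known to be optimal in high dimension~\cite{Zhou}. Their theorem can therefore be improved in order only by exploiting the dimension or further smoothness. We do both, and determine how much can be gained. Set
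\begin{equation}\label{eq:par}
r=\Big(\frac{\eps}{H}\Big)^{1/q},\qquad T=\frac{\Delta}{\eps r},\qquad \kappa=\frac{Lr}{\eps},\qquad \nu=\frac{q-1}{q+1}.
\end{equation}
Our result is that the deterministic query complexity is of order
\begin{equation}\label{eq:main}
\min\big\{\sqrt\kappa\,T,\ \ d+d^{\nu}T\big\},
\end{equation}
and that a single method, which knows none of $q,L,H,\Delta,\eps$, attains it (Theorems~\ref{thm:upper} and~\ref{thm:lower}). In particular, we obtain the following.
\begin{itemize}
\item For $q=2$, the bound of~\cite{MT} improves to $O(\min\{\eps^{-7/4},d^{1/3}\eps^{-3/2}\})$ under the same assumptions. The one initial guess made by the method enters only through an additive logarithm.
\item For $q=3$, the dimension-free bound is $O(\eps^{-5/3})$. This removes the logarithmic factor of~\cite{guilty,XJC}, a gap left open in~\cite{Zhang2}.
\item For $q=3$, the dimension-dependent bound is $O(d+d^{1/2}\eps^{-4/3})$, compared with $\tilde O(d\eps^{-4/3})$ in~\cite{Hinder}.
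\item For every $q\in(1,3]$, the lower bound matches in all of $L,H,\Delta,\eps,d$, provided that $d\ge C\log^2(\kappa T)$.
\end{itemize}

\paragraph{Notation}
The norm $\|\cdot\|$ is Euclidean for vectors and is the induced norm for matrices and multilinear forms. Constants $c$, $C$ and those hidden in $O(\cdot)$ depend at most on $q$. The symbol $\tilde O$ also hides logarithmic factors.

\section{Related work}
Table~\ref{tab} lists the upper bounds closest to ours.

\begin{table}[t]
\centering\small
\caption{Query bounds for fixed $L,H,\Delta$. A check mark indicates a parameter-free method.}\label{tab}
\begin{tabular}{cllc}\toprule
$q$&Reference&Queries&Parameter-free\\\midrule
2&\cite{LL}&$O(\eps^{-7/4})$&\\
&\cite{MT}&$O(\eps^{-7/4})$&\checkmark\\
&\cite{Marumo}&$O(d^{1/4}\eps^{-13/8})$&\checkmark\\
&\cite{CLLZ,Wu}&$O(d+d^{1/3}\eps^{-3/2})$&\\
&\textbf{This work}&$O(\min\{\eps^{-7/4},d^{1/3}\eps^{-3/2}\})$&\checkmark\\\midrule
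3&\cite{guilty}&$O(\eps^{-5/3}\log\eps^{-1})$&\\
&\cite{XJC}&$\tilde O(\eps^{-5/3})$&\checkmark\\
&\cite{Hinder}&$\tilde O(d\eps^{-4/3})$, randomized&\\
&\cite{ZSS}&$O(d^2+d^{4/3}\eps^{-4/3})$&\\
&\textbf{This work}&$O(\min\{\eps^{-5/3},d^{1/2}\eps^{-4/3}\})$&\checkmark\\\bottomrule
\end{tabular}
\end{table}

\subsection{Dimension-free bounds}
Carmon et al.~\cite{guilty} obtained the exponents $7/4$ for $q=2$ and $5/3$ for $q=3$, each with a logarithmic factor. For $q=2$, Li and Lin~\cite{LL} removed the logarithm and~\cite{MT} removed the need for parameters. The method of~\cite{MT2} adapts to all $q\le2$, so our dimension-free exponent is new in its logarithm-free form only for $q>2$. Xiong, Jerad and Cartis~\cite{XJC} gave a parameter-free $\tilde O(\eps^{-5/3})$ method for $q=3$.

Zhou~\cite{Zhou} proved that both exponents are optimal for deterministic methods, improving on~\cite{LB2}. Lower bounds for randomized methods followed~\cite{Zhang1,ZSS,Zhang2}. These constructions need a dimension at least of the order of the number of queries.

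\subsection{Dimension-dependent bounds}
For $q=2$, Jiang, Mokhtari and Patitucci~\cite{JMP} obtained $O(d^{1/4}\eps^{-13/8})$, and Marumo~\cite{Marumo} made this parameter-free. Reusing a Hessian over many steps~\cite{DCJ} leads to an adaptive $O(d^{1/2}\eps^{-3/2})$ method~\cite{DG}, and to $\tilde O(d+d^{1/3}\eps^{-3/2})$ with known constants~\cite{ABSZ}. Chen et al.~\cite{CLLZ} removed the logarithms; a gradient-only version is given in~\cite{Wu}. We know of no earlier parameter-free method with this bound.

Wu et al.~\cite{Wu} proved $\Omega(\min\{d^{1/3}T,T^{3/2}\})$ for $q=2$ and $d\ge C\log T$, even for randomized methods, but with no prescribed $L$. Our lower bound is for deterministic methods, respects $L$, and covers all $q\in(1,3]$.

\subsection{Sources of the techniques}
Running accelerated gradient descent (AGD) until convexity visibly fails is the idea of~\cite{guilty}, and Lemma~\ref{lem:line} is a variant of their third-order negative curvature step. Our momentum schedule is of the type introduced in~\cite{KF,LPR} for making gradients small, and our refinement step is a form of accumulative regularization~\cite{LOZ}. For convex functions, the Hessian controls the third derivative~\cite{Nesterov}; He and Zhang~\cite{HZ} exploit third-order smoothness in nonconvex problems with a Hessian oracle. Lemma~\ref{lem:probe} is a testable nonconvex counterpart of the former fact. The lower bound combines the resisting oracle of~\cite{LB1,LB2}, a block chain in the spirit of~\cite{Zhou}, and a hierarchy of growing scales as in~\cite{Wu}.

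\section{Two lemmas on cubic models}\label{sec:prelim}
Let $\mathcal T_z=\nabla^3f(z)$ if $q>2$ and $\mathcal T_z=0$ otherwise, and let
\[
\pi_z(s)=\ip{\nabla f(z)}{s}+\tfrac12\nabla^2f(z)[s,s]+\tfrac16\mathcal T_z[s,s,s].
\]
Assumption~\ref{asm}(b) and Taylor's theorem give
\begin{equation}\label{eq:taylor}
\|\nabla^2f(z+s)-\nabla^2f(z)-\mathcal T_z[s]\|\le H\|s\|^{q-1},\qquad
|f(z+s)-f(z)-\pi_z(s)|\le\tfrac H2\|s\|^{q+1}.
\end{equation}
The algorithm never forms this model. Instead, a few function values will either exhibit a decrease or bound the cubic term. The two lemmas below make this precise; they are proved in Appendix~\ref{app}.

\begin{lemma}[Near-convexity along a line]\label{lem:line}
Let $\|s\|\le\eta$, and suppose that $f(u+ts)\ge f(u)-\delta$ for $t\in\{\pm\frac12,\pm1\}$. Then $\nabla^2f(u+ts)[s,s]\ge-4\delta-3H\eta^{q+1}$ for all $|t|\le\frac16$.
\end{lemma}

For the second lemma, let $\hat B$ be a symmetric matrix and let $B$ be obtained from it by replacing the negative eigenvalues with zero. For a \emph{level} $\lambda>0$, define
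\[
P_\lambda=I+B/\lambda,\qquad \|s\|_\lambda=\ip{s}{P_\lambda s}^{1/2},\qquad \|s\|_\lambda^*=\ip{s}{P_\lambda^{-1}s}^{1/2}.
\]
Note that $\|s\|\le\|s\|_{\lambda'}\le\|s\|_\lambda$ for $\lambda'\ge\lambda$. We test pairs of points $(a,b)$ with
\begin{align}
f(b)-f(a)-\ip{\nabla f(a)}{b-a}&\le\lambda\|b-a\|_\lambda^2,\label{eq:T1}\\
\|\nabla f(b)-\nabla f(a)-B(b-a)\|^*_\lambda&\le\tfrac\lambda8\|b-a\|_\lambda.\label{eq:T2}
\end{align}
Suppose that $(a,b)$ violates one of the tests. Put $v=b-a$. Put $v'=v$ if the violated test is~\eqref{eq:T1}, and $v'=P_\lambda^{-1}(\nabla f(b)-\nabla f(a)-Bv)$ otherwise. Given points $z,x$ and $R>0$, the twenty \emph{probes} are
\begin{equation}\label{eq:probes}
z\pm Ru,\qquad z+\tfrac12(x-z),\qquad z+2(x-z),\qquad z\pm50(y-z)\pm h\pm h'\quad(y\in\{a,b\}).
\end{equation}
Here $u$ is a unit eigenvector for the least eigenvalue of $\hat B$, and $h,h'$ are the positive multiples of $v,v'$ with $\|h\|_\lambda=\|h'\|_\lambda=250R$. Throughout the paper $\gamma=10^{-4}$. A probe $p$ is \emph{accepted} if
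\begin{equation}\label{eq:accept}
f(p)\le f(z)-\gamma\lambda\big(R^2+\|p-z\|^2\big).
\end{equation}

\begin{lemma}[Stability of the Hessian]\label{lem:probe}
Suppose that $f(x)\le f(z)$, that $\|x-z\|$, $\|a-x\|_\lambda$ and $\|b-x\|_\lambda$ are at most $2R$, and that $(a,b)$ violates~\eqref{eq:T1} or~\eqref{eq:T2}. If no probe is accepted, then
\[
\lambda\le C\big(HR^{q-1}+\|\hat B-\nabla^2f(z)\|\big).
\]
\end{lemma}

The bound does not involve $\mathcal T_z$. For $q=3$, the Hessian may change by $\|\mathcal T_z\|R$ over a distance $R$. Unless a large decrease is available, the algorithm nevertheless sees a change of only $O(HR^2)$.

\section{Algorithm}
Algorithm~\ref{alg:main} keeps a current point $x$, a radius $\eta$, and a point $\bar x$ with $\|\nabla f(\bar x)\|\le g$. One pass through its outer loop is an \emph{epoch}. An epoch tries either to lower $f$ by $\gamma g\eta$ or to halve $g$, through a sequence of \emph{trials} (Algorithm~\ref{alg:trial}). In mode~I we have $B=0$, and no matrix is used. In mode~II, $B$ comes from finite differences.

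\begin{algorithm}[t]
\caption{Restarted AGD with an adaptive radius}\label{alg:main}
\begin{algorithmic}[1]
\Require $x_\init\in\R^d$, $\eta_\init>0$, mode I or II
\State $x,\bar x\gets x_\init$, \ $g\gets\|\nabla f(x)\|$ (stop if $g=0$), \ $B\gets0$, \ $\eta\gets\eta_\init$
\State\label{ln:init} double or halve $\eta$ until $f(x-\eta\nabla f(x)/g)\le f(x)-g\eta/2$ holds for $\eta$ but not for $2\eta$
\Loop
 \If{mode II and a refresh is due} $z\gets x$, \ $\eta_z\gets\eta$, \ compute $\hat B$ and $B$\EndIf
 \State $N\gets1$
 \Repeat
  \State run \textsc{Trial}$(x,g,\eta,N)$
  \If{the outcome is $\Viol(a,b,\lambda')$}
   \State $N\gets2\sqrt{\lambda'\eta/g}$
   \If{mode II}
    \State evaluate the probes \eqref{eq:probes} at level $\lambda'$, with $R$ from \eqref{eq:R}
    \If{a probe $p$ is accepted} change the outcome to $\Dec(p)$
    \ElsIf{$N>R/\eta$} change the outcome to \Fail\label{ln:cap}\EndIf
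   \EndIf
  \EndIf
 \Until{the outcome is not \Viol}
 \If{$\Dec(p)$} $x\gets p$, \ $\eta\gets2\eta$\EndIf
 \If{$\Grad(p)$} $\bar x\gets p$, \ $g\gets g/2$\EndIf
 \If{\Fail} $\eta\gets\eta/2$\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{\textsc{Trial}$(x,g,\eta,N)$}\label{alg:trial}
\begin{algorithmic}[1]
\State $\lambda\gets N^2g/\eta$, \ $x_{-1},x_0\gets x$, \ $\Phi(\cdot)\gets f(\cdot)+\frac g{2\eta}\|\cdot-x\|_\lambda^2$
\For{$i=0,\dots,N$}
 \State $y_i\gets x_i+\theta_i(x_i-x_{i-1})$; \ \textsc{Check}$(x_i,y_i)$
 \State $s\gets-\frac1{3\lambda}P_\lambda^{-1}\nabla\Phi(y_i)$, shortened to $\|s\|_\lambda=\eta$ if it is longer; \ $x_{i+1}\gets y_i+s$
 \If{$(y_i,x_{i+1})$ violates \eqref{eq:T1}} \Return $\Viol(y_i,x_{i+1},\lambda)$\EndIf
 \If{$f(x_{i+1})\le f(x)-\gamma g\eta$} \Return $\Dec(x_{i+1})$\EndIf
\EndFor
\For{$i=0,\dots,N-1$} \textsc{Check}$(x_{N+1},y_i)$\EndFor
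\State\label{ln:ref} $p_0\gets x_N$, \ $\zeta_0\gets\nabla f(p_0)$
\For{$j=0,1,\dots$}
 \If{$\|\nabla f(p_j)\|\le g/2$} \Return $\Grad(p_j)$\EndIf
 \State $\lambda_j\gets4^j\lambda$, \ $p_{j+1}\gets p_j-(B+\lambda_jI)^{-1}\zeta_j$
 \If{$(p_j,p_{j+1})$ violates \eqref{eq:T2} at level $\lambda_j$} \Return $\Viol(p_j,p_{j+1},\lambda_j)$\EndIf
 \State\label{ln:refend} $\zeta_{j+1}\gets\nabla f(p_{j+1})-\nabla f(p_j)-B(p_{j+1}-p_j)$
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Momentum}
We set $\theta_0=\theta_N=0$ and
\begin{equation}\label{eq:tau}
\tau_{N-1}=3,\qquad \tau_{i-1}=1+\sqrt{\tau_i^2-\tau_i+1}\quad(0\le i<N),\qquad \theta_i=\frac{\tau_i-1}{\tau_{i-1}}\quad(0<i<N).
\end{equation}
Since $\tau_{i-1}\ge\tau_i+\frac12$, all $\theta_i$ lie in $[0,1]$.

\paragraph{Convexity check}
The call \textsc{Check}$(u,y)$ does nothing if
\begin{equation}\label{eq:cvx}
\Phi(u)\ge\Phi(y)+\ip{\nabla\Phi(y)}{u-y}.
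\end{equation}
Otherwise it evaluates $f$ at $u+ts$ for $t\in\{\pm\frac12,\pm1\}$, where $s=\eta(y-u)/\|y-u\|_\lambda$, and ends the trial. The outcome is $\Dec(p)$ if one of these points $p$ has $f(p)\le f(x)-\gamma g\eta$, and \Fail{} if none does.

\paragraph{Refinement (Lines \ref{ln:ref}--\ref{ln:refend} of Algorithm~\ref{alg:trial})}
AGD makes the gradient small only in the weak norm $\|\cdot\|^*_\lambda$. The last loop converts this into a Euclidean bound.

\paragraph{Preconditioner}
A refresh is due before the first epoch, and whenever the epochs since the last refresh have used at least $d$ queries. A refresh and the epochs that follow it form a \emph{period}. The matrix $\hat B$ is the symmetric part of the matrix with columns
\[
\frac{\nabla f(z+te_i)-\nabla f(z-te_i)}{2t},\qquad t=2^{-d}\eta_z,\qquad i=1,\dots,d.
\]
(For $q\ge2$, the choice $t=\eta_z/\sqrt d$ works equally well.) The probes use
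\begin{equation}\label{eq:R}
R=\eta_z+\eta+\frac{f(z)-f(x)}{\gamma g}.
\end{equation}

\section{Complexity analysis}
Assumption~\ref{asm} is in force throughout this section.

\subsection{Outcome of a trial}
\begin{proposition}\label{prop:trial}
A trial has the following properties.
\begin{enumerate}
\item[(a)] $\Dec(p)$ implies $\|p-x\|\le2\eta$.
\item[(b)] \Fail{} implies $H\eta^q>g/4$.
\item[(c)] $\Viol(a,b,\lambda')$ implies $\|a-x\|_{\lambda'}\le2\eta$ and $\|b-x\|_{\lambda'}\le2\eta$.
\item[(d)] It uses $O(N)$ queries, plus one for each refinement step. The refinement stops no later than at the first $j$ with $\lambda_j\ge\|B\|$.
\end{enumerate}
\end{proposition}

The proposition rests on the next lemma. Its point is that every convexity inequality needed by AGD involves a point at which $f$ is at most $f(x)$, so that Lemma~\ref{lem:line} applies. Write $v_i=x_i-x_{i-1}$.

\begin{lemma}\label{lem:agd}
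Every $x_i$ whose computation does not end the trial satisfies
\begin{equation}\label{eq:stay}
f(x_i)\le\Phi(x_i)\le f(x),\qquad\|x_i-x\|_\lambda\le\eta/50,\qquad\|v_i\|_\lambda\le\eta/100.
\end{equation}
If the trial reaches the refinement, then $\|\nabla f(x_N)\|_\lambda^*\le g/5$.
\end{lemma}

\begin{proof}
Let $(u,v)=\frac{3\lambda}2\ip{u}{P_\lambda v}$ and $|v|^2=(v,v)$. Since $g/\eta\le\lambda$, a step that passes~\eqref{eq:T1} satisfies
\begin{equation}\label{eq:desc}
\Phi(x_{i+1})\le\Phi(y_i)+\ip{\nabla\Phi(y_i)}{s}+|s|^2.
\end{equation}
If the step was not shortened and~\eqref{eq:cvx} holds for $(u,y_i)$, it follows that
\begin{equation}\label{eq:fund}
\Phi(x_{i+1})\le\Phi(u)+|y_i-u|^2-|x_{i+1}-u|^2.
\end{equation}

We show by induction that $\Phi(x_i)+|v_i|^2\le f(x)$. Together with $f(x_i)>f(x)-\gamma g\eta$, this gives $\frac g{2\eta}\|x_i-x\|_\lambda^2+|v_i|^2<\gamma g\eta$ and hence~\eqref{eq:stay}. Suppose that step $i$ passes both~\eqref{eq:cvx} and~\eqref{eq:T1}. If it was shortened, then $G=\|\nabla\Phi(y_i)\|_\lambda^*>3\lambda\eta$, and~\eqref{eq:desc}, \eqref{eq:cvx} give
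\[
\Phi(x_{i+1})\le\Phi(x_i)+G\|v_i\|_\lambda-G\eta+\tfrac32\lambda\eta^2\le f(x)-\lambda\eta^2\le f(x)-g\eta,
\]
so the trial ends. Otherwise~\eqref{eq:fund} with $u=x_i$ gives
\begin{equation}\label{eq:A}
\Phi(x_{i+1})+|v_{i+1}|^2\le\Phi(x_i)+\theta_i^2|v_i|^2,
\end{equation}
which completes the induction.

Now suppose that the refinement is reached. Put $\delta_i=\Phi(x_i)-\Phi(x_{N+1})$ and $w_i=x_{N+1}-x_i$. For $i<N$, inequality~\eqref{eq:fund} with $u=x_{N+1}$ reads
\begin{equation}\label{eq:B}
\delta_{i+1}\le|v_{i+1}|^2+2(v_{i+1},w_{i+1})-2\theta_i(v_i,w_i)+\theta_i^2|v_i|^2.
\end{equation}
Define
\[
U_i=\delta_i+\Big(1-\frac2{\tau_{i-1}}\Big)|v_i|^2-\frac2{\tau_{i-1}}(v_i,w_i).
\]
Add~\eqref{eq:A} and~\eqref{eq:B} with weights $1-1/\tau_i$ and $1/\tau_i$. Because $\tau_i(\tau_i-1)=\tau_{i-1}(\tau_{i-1}-2)$ and $v_0=0$, the result is $U_{i+1}\le(1-1/\tau_i)U_i$. Moreover,
\[
\tau_{i-1}^2\le\tau_i^2+\tau_i+1+\frac3{4\tau_i-2}\le\frac{\tau_i^3}{\tau_i-1},
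\]
so $1-1/\tau_i\le\tau_i^2/\tau_{i-1}^2$. Since $\tau_{-1}\ge N/2$ and $U_0=\delta_0<\gamma g\eta$, we obtain $U_N\le36\gamma g\eta/N^2$.

On the other hand, \eqref{eq:A} with $\theta_N=0$ gives $\delta_N\ge|v_{N+1}|^2$. Therefore
\[
U_N\ge|v_{N+1}|^2+\tfrac13|v_N|^2-\tfrac23(v_N,v_{N+1})\ge\tfrac23|v_{N+1}|^2,
\]
and $(\|\nabla\Phi(x_N)\|_\lambda^*)^2=6\lambda|v_{N+1}|^2\le324\gamma g^2=(0.18g)^2$. By~\eqref{eq:stay}, the gradient of the regularizer has dual norm at most $0.02g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
By~\eqref{eq:stay}, every point queried before the refinement is within $2\eta$ of $x$ in the norm $\|\cdot\|_\lambda$. This proves (a), and also (c) for violations of~\eqref{eq:T1}.

For (b), suppose that \textsc{Check}$(u,y)$ returns \Fail. By~\eqref{eq:stay}, $f(u)\le f(x)$ and $\|y-u\|_\lambda\le\eta/6$. Lemma~\ref{lem:line} with $\delta=\gamma g\eta$ shows that $t\mapsto\Phi(u+ts)$ has second derivative at least $(1-4\gamma)g\eta-3H\eta^{q+1}$ on $[0,\frac16]$. This quantity is negative because~\eqref{eq:cvx} fails, and (b) follows.

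In the refinement, put $s_j=p_{j+1}-p_j$, so that $\lambda_j\|s_j\|_{\lambda_j}=\|\zeta_j\|^*_{\lambda_j}$. Passing~\eqref{eq:T2} means $\|\zeta_{j+1}\|^*_{\lambda_j}\le\frac18\|\zeta_j\|^*_{\lambda_j}$. Also $\|\cdot\|^*_{4\lambda}\le2\|\cdot\|^*_\lambda$. By Lemma~\ref{lem:agd},
\[
\lambda_j\|s_j\|_{\lambda_j}=\|\zeta_j\|^*_{\lambda_j}\le4^{-j}g/5.
\]
In particular $\|s_j\|_{\lambda_j}\le16^{-j}\eta/5$, which completes (c). By induction, $\nabla f(p_j)=\zeta_j-\sum_{i<j}\lambda_is_i$. If $\lambda_j\ge\|B\|$, then $\|\zeta_j\|\le\sqrt2\|\zeta_j\|^*_{\lambda_j}$, so
\[
\|\nabla f(p_j)\|\le\frac g5\Big(\sqrt2\,4^{-j}+\sum_{i<j}4^{-i}\Big)\le\frac g2.
\]
This proves (d).
\end{proof}

\subsection{Bounds on the radius}
From now on we assume $T,\kappa\ge1$ and $\|\nabla f(x_\init)\|>\eps$, and we consider only epochs that start with $g>\eps$. Let $g_k,\eta_k$ be the values at the start of epoch $k$.

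\begin{proposition}\label{prop:radius}
There is a constant $c\in(0,1)$ for which the following holds in both modes. Call epoch $k$ \emph{early} if $\eta_k\le cr$.
\begin{enumerate}
\item[(a)] $\sum_kg_k\eta_k=O(\Delta)$.
\item[(b)] There are $O(\log2\kappa)$ early epochs, and the sum of $\sqrt{\eta_k/g_k}$ over them is $O(\sqrt{r/\eps})$.
\item[(c)] There are $O(\log2\kappa T)$ epochs that end with \Grad.
\end{enumerate}
\end{proposition}

We first examine the outcomes that are specific to mode~II.

\begin{lemma}\label{lem:modeII}
In mode II, an accepted probe $p$ satisfies $f(p)\le f(x)-\gamma g\eta$. A violation at level $\lambda'$ without an accepted probe implies $\lambda'\le CHR^{q-1}$.
\end{lemma}

\begin{proof}
Since $\lambda'\ge g/\eta$ and $R\ge\eta$, we have $\lambda'R\ge g$. Hence~\eqref{eq:accept} gives
\[
f(z)-f(p)\ge\max\{\gamma gR,\ 2\gamma g\|p-z\|\}.
\]
With~\eqref{eq:R}, this proves the first claim. With Proposition~\ref{prop:trial}(a), it also shows that the inequality $\|x-z\|\le2(f(z)-f(x))/(\gamma g)$ is preserved throughout a period; here we use that $g$ never increases. Thus $\|x-z\|\le2R$.

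The $i$th difference quotient is the average of $\nabla^2f(z+t'e_i)e_i$ over $|t'|\le t$, in which the term $\mathcal T_z$ cancels. By~\eqref{eq:taylor},
\[
\|\hat B-\nabla^2f(z)\|\le\sqrt d\,2^{-d(q-1)}H\eta_z^{q-1}\le CHR^{q-1}.
\]
Now apply Lemma~\ref{lem:probe}, using Proposition~\ref{prop:trial}(c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:radius}]
The inequality on Line~\ref{ln:init} holds for $\eta\le g/L$ and fails for $\eta>2\Delta/g$. Hence
\begin{equation}\label{eq:first}
\frac{g_1}{2L}<\eta_1\le\frac{2\Delta}{g_1}.
\end{equation}
In particular $g_1^2\le4L\Delta=4\kappa T\eps^2$, which gives (c).

A \Dec{} doubles $g_k\eta_k$ and lowers $f$ by at least $\gamma g_k\eta_k$. The other two outcomes halve $g_k\eta_k$. So the sum of $g_k\eta_k$ over the \Dec{} epochs is at most $\Delta/\gamma$. By telescoping, the sum over the other epochs is at most $2g_1\eta_1+2\Delta/\gamma$. This proves (a).

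Next, every \Fail{} implies $H\eta^q\ge g/C$. For a failed trial this is Proposition~\ref{prop:trial}(b). On Line~\ref{ln:cap}, Lemma~\ref{lem:modeII} gives
\[
(R/\eta)^{q-1}\le(R/\eta)^2<4\lambda'\eta/g\le CHR^{q-1}\eta/g,
\]
which is the same conclusion. As $g>\eps$, we can choose $c$ so that $\eta$ is halved only when $\eta>2cr$. The early epochs therefore form an initial segment, and none of them fails. Along this segment $\eta_k/g_k$ doubles at each epoch and lies between $1/(2L)$ and $r/\eps$. This proves (b).
\end{proof}

\subsection{Main results}
\begin{theorem}\label{thm:upper}
Suppose that Assumption~\ref{asm} holds and that $T,\kappa\ge1$. Let $\ell_0=|\log(r/\eta_\init)|$. Algorithm~\ref{alg:main} reaches $g\le\eps$, and hence $\|\nabla f(\bar x)\|\le\eps$, within
\begin{align}
&O\big(\sqrt\kappa\,T+\ell_0\big)=O\big(L^{1/2}H^{1/(2q)}\Delta\,\eps^{-(3q+1)/(2q)}+\ell_0\big)&&\text{queries in mode I},\label{eq:I}\\
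&O\big(d+d^\nu T+\log^2(2\kappa T)+\ell_0\big)&&\text{queries in mode II}.\label{eq:II}
\end{align}
\end{theorem}

By~\eqref{eq:first}, $r/(2\kappa)\le\eta_1\le2Tr$. So Line~\ref{ln:init} costs $O(\ell_0+\log2\kappa T)$ queries, and it remains to count the epochs and the refreshes.

\begin{proof}[Proof of bound~\eqref{eq:I}]
With $B=0$ the refinement stops at once, and~\eqref{eq:T1} holds whenever $\lambda\ge L/2$. Since $N$ doubles from trial to trial, epoch $k$ costs $O(1+\sqrt{L\eta_k/g_k})$ queries. By Proposition~\ref{prop:radius}(b), the early epochs cost $O(\sqrt\kappa)$ in total. Any other epoch has $\eta_k>cr$ and costs $O(\sqrt\kappa\,\eta_k/r)$. Finally, $\sum_k\eta_k/r=O(T)$ by Proposition~\ref{prop:radius}(a).
\end{proof}

\begin{proof}[Proof of bound~\eqref{eq:II}]
Let $\ell=\log(2d\kappa T)$. We have $\|B\|\le\sqrt d\,L$, and $\eta_k/g_k=O(\Delta/\eps^2)$ by Proposition~\ref{prop:radius}(a). So every refinement has $O(\ell)$ steps.

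Fix a period, and define $m$ by
\[
m\eps r=(\text{decrease of $f(x)$ over the period})+\sum_{k\text{ in the period}}g_k\eta_k.
\]
Let $E$ be $\ell$ times the number of its epochs that are early or end with \Grad. By Proposition~\ref{prop:radius}, summing over all periods gives
\begin{equation}\label{eq:sums}
\sum m=O(T),\qquad\sum E=O(\ell\log2\kappa T)=O(d+\log^2(2\kappa T)).
\end{equation}
Within the period, $R=O(mr)$ and $\sum_k\eta_k\le mr$.

\paragraph{Cost of an epoch}
The value of $N$ at least doubles from trial to trial. A refinement that is followed by another trial has no more steps than the new value of $N$. So an epoch costs $O(N)$, for the $N$ of its last trial, plus the refinement of that trial. By Line~\ref{ln:cap} and Lemma~\ref{lem:modeII}, this $N$ satisfies
\[
N\le\frac R\eta,\qquad N=O\bigg(1+m^{(q-1)/2}\sqrt{\frac{\eps\eta}{rg}}\bigg).
\]
By Proposition~\ref{prop:radius}(b) and $m^{(q-1)/2}\le1+m$, the early epochs of the period together cost $O(E+m)$.

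Consider any other epoch, so that $m\ge\eta/r>c$. If its last refinement ends with \Grad, we charge that refinement to $E$. If it ends with a violation at level $\lambda'$, then either $\lambda'\le CHR^{q-1}$, or a probe is accepted and $\gamma\lambda'\eta^2\le m\eps r$. In both cases $\lambda'\eta/g=O(m^q)$, so the refinement has $O(\log(2+m))$ steps. Apart from the charge to $E$, the epoch therefore costs
\[
O\big(\min\{m,\ m^{(q-1)/2}\eta/r\}\big).
\]

\paragraph{Cost of a period}
Each single epoch costs $O(E+m)$. The refresh costs $2d$, and all epochs but the last use fewer than $d$ queries in total. So the period costs $O(d+E+m)$.

On the other hand, its epochs together cost $O(E+m+m^{(q+1)/2})$, and this total is at least $d$ unless the period is the last one. Then either $d=O(E+m)$ or $d^{2/(q+1)}=O(m)$. In both cases $d=O(E+d^\nu m)$. Thus every period but the last costs $O(E+d^\nu m)$, and~\eqref{eq:sums} finishes the proof.
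\end{proof}

\begin{corollary}\label{cor:both}
Run the two modes side by side, alternating their queries, and report the point $\bar x$ with the smaller $g$. This method needs $O(\min\{\sqrt\kappa\,T,\ d+d^\nu T+\log^2(2\kappa T)\}+\ell_0)$ queries, simultaneously for all $(q,L,H)$ that satisfy Assumption~\ref{asm} and all $\eps$ with $T,\kappa\ge1$.
\end{corollary}

For fixed $L,H,\Delta$, the two terms of the minimum balance at $d\approx\sqrt T$. This gives the bounds in Table~\ref{tab}.

\subsection{Discussion}
\paragraph{The exponent $\nu$}
Progress $\eps r$ is made in steps of length about $r$. After $m$ such steps, Lemma~\ref{lem:probe} leaves an effective condition number of $m^{q-1}$, so that a step costs $m^{(q-1)/2}$ queries. A refresh is paid for when $m\cdot m^{(q-1)/2}\approx d$. The cost per step is then $d^\nu$.

\paragraph{Adaptivity}
The method never estimates $H$ or $q$. It learns only whether the radius was too large, and Proposition~\ref{prop:radius}(a) charges every such mistake to an earlier decrease or to the initial radius.

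\paragraph{Computation}
Mode II needs one eigendecomposition per period, and thus $O(d^2)$ amortized arithmetic operations per query. We work in exact arithmetic, have not optimized the constants, and make no claim about practical performance.

\section{Lower bound}
In a deterministic method, each query is a function of the earlier answers and possibly of $d,q,L,H,\Delta,\eps$. The output counts as one more query. We take $x_\init=0$. All constants in this section are absolute.

\begin{theorem}\label{thm:lower}
There are constants $c,C>0$ with the following property. Let $q\in(1,3]$, $\kappa\ge1$, $T\ge C$ and $d\ge C\log^2T$. For every deterministic method there is an $f\in C^\infty(\R^d)$ satisfying Assumption~\ref{asm} and $f(0)-\inf f\le\Delta$ such that $\|\nabla f\|>\eps$ at each of the first $c\min\{\sqrt\kappa\,T,\ d+d^\nu T\}$ queries.
\end{theorem}

Together with Corollary~\ref{cor:both}, this shows that~\eqref{eq:main} is the exact order of the deterministic complexity when $\kappa\ge1$, $T\ge C$ and $d\ge C\log^2(\kappa T)$. Knowing the parameters saves only a constant factor and the additive term $\ell_0$. The theorem does not cover randomized methods or smaller dimensions. For $q\in\{2,3\}$ and sufficiently large $d$, randomization is known not to improve the exponent~\cite{Zhang1,ZSS,Zhang2}.

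The theorem follows from a normalized statement.

\begin{proposition}\label{prop:hard}
There is a constant $C_0\ge1$ with the following property. Let $m\ge C_0$ be even, and let $K\ge1$ and $l\ge0$ be integers. Suppose that $l=0$ or $K^2\le m^{q-1}$, and that $d\ge4mK+C_0l\log(2^lmK)$. For every deterministic method there is an $F\in C^\infty(\R^d)$ satisfying Assumption~\ref{asm} with $(L,H)=(C_0K^2,C_0)$ such that $F(0)-\inf F\le C_02^lm$ and $\|\nabla F\|\ge1/5$ at the first $2^{l-1}mK$ queries.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\rho=6C_0r$ and $f(x)=6\eps\rho F(x/\rho)$. Then $\|\nabla f\|>\eps$ at the relevant queries. The function $f$ belongs to the required class if $K^2\le\kappa$ and $2^lm\le T':=T/(36C_0^2)$. We make two choices of parameters.

First take $l=0$, $m=2\lfloor\frac12\min\{T',d/4\}\rfloor$ and $K=\lfloor\min\{\sqrt\kappa,d/(4m)\}\rfloor$. This gives $\Omega(\min\{\sqrt\kappa\,T,d\})$ queries. That suffices if $d^{2/(q+1)}>T'$, because then $d^\nu T=O(d)$.

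Otherwise also take
\[
m=2\lfloor d^{2/(q+1)}/16\rfloor,\qquad K=\lfloor\min\{\sqrt\kappa,m^{(q-1)/2}\}\rfloor,\qquad l=\lfloor\log_2(T'/m)\rfloor.
\]
Then $4mK\le d/2$. For large $C$ we also have $C_0l\log(2^lmK)\le C_0\log_2T\cdot\log(Td)\le d/2$. This gives $\Omega(\min\{\sqrt\kappa,d^\nu\}T)$ queries. The larger of the two bounds has the claimed order.
\end{proof}

To prove the proposition, we build a chain that takes about $mK$ queries to traverse. We then make the method traverse $2^l$ differently rotated copies of it, one after another, in the same coordinates.

\subsection{Setting}
Fix a smooth function $\psi$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has $\psi'>0$ on $(0,1)$. Being nonnegative with a bounded second derivative, it satisfies $\psi'\le C_\psi\sqrt\psi$ for some constant $C_\psi$. Fix a smooth nondecreasing $\phi:\R\to[0,\bar\phi]$ that is constant near $\pm\infty$ and has $\phi'\ge6+2C_\psi$ on $[-10,10]$.

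Suppose for now that $K\le m$. Let $n=m(K+1)$ and $\sigma_i=(3/2)^im$, and let $k$ be the least integer greater than $200\log(2^ln)$. Define spaces and confining functions by $X_0=\R^{2n}$, $\beta_0=0$, and
\[
X_{i+1}=X_i\times\R^k\times\R^k,\qquad\beta_{i+1}(y,w,w')=\beta_i(y)+b_i(w)+b_i(w'),\qquad b_i(w)=\sqrt{\sigma_i^2+\|w\|^2}-\sigma_i.
\]
The $X_0$-component of a point is denoted by $x$. Put $D_0=\bar\phi m$ and $D_{i+1}=2D_i+3\bar\phi\sigma_i$, so that $D_i\le7\bar\phi2^im$.

For $0\le i\le l$ we construct a family $\mathcal G_i$ of triples $(Q,V,\chi)$ of smooth functions on $X_i$. The function $\chi$ signals that the task is complete. The families have three properties.
\begin{enumerate}
\item[(P1)] $\|x\|^2/6\le Q\le3K^2\|x\|^2$, \ $\ip{\nabla_xQ}{x}\ge2Q$, \ $-D_i\le V\le0$, \ and $0\le\chi\le1$.
\item[(P2)] For every $a\in[0,\bar\phi\sigma_i]$, we have $\|\nabla(Q+V+\beta_i-a\chi)\|\ge1/5$ wherever $\chi<1$.
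\item[(P3)] For every deterministic method that receives the values and gradients of both $Q$ and $V$, some triple in $\mathcal G_i$ has $\chi=0$ at the first $2^in/2$ queries.
\end{enumerate}

\subsection{A single chain}
Order the coordinates $\xi_{j,h}$ of $\xi\in\R^n$ lexicographically, where $1\le j\le m$ and $0\le h\le K$. Write $s_j=\zeta_{j,0}=\xi_{j,0}$ and $t_j=\zeta_{j,K}=\xi_{j,K}$, and put $\zeta_{j,h}=\sqrt K\xi_{j,h}$ for $0<h<K$. Let
\[
A(\xi)=\sum_{j=1}^mA_j,\qquad A_j=\frac12\Big(s_j^2+t_j^2+K\sum_{h=0}^{K-1}(\zeta_{j,h+1}-\zeta_{j,h})^2\Big).
\]
The Cauchy--Schwarz inequality gives $\zeta_{j,h}^2\le4A_j$, and so $\|\xi\|^2/6\le A(\xi)\le3K^2\|\xi\|^2$. For each $U\in\R^{2n\times n}$ with orthonormal columns, set $\xi=U^\top x$ and $t_0=1$, and include in $\mathcal G_0$ the triple
\begin{gather*}
Q=3K^2\|x\|^2-\big(1-\psi(\|x\|/m-1)\big)\big(3K^2\|\xi\|^2-A(\xi)\big),\\
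V=-\sum_{j=1}^m\psi(t_{j-1})\phi(s_j),\qquad\chi=\frac2m\sum_{j>m/2}\psi(t_j).
\end{gather*}

\begin{lemma}\label{lem:base}
If $m$ exceeds a constant, then $\mathcal G_0$ satisfies (P1)--(P3).
\end{lemma}

\begin{proof}
Property (P1) holds because $Q$ interpolates, monotonically in $\|x\|$, between two ordered quadratic forms.

For (P2), first let $\|x\|>m$. Then $\|\nabla Q\|\ge m/3$ by (P1), whereas $\|\nabla V\|+a\|\nabla\chi\|=O(\sqrt m)$. Now let $\|x\|\le m$, and suppose that the gradient norm is below $1/5$. Differentiate along the two directions in block $j$ given by $\zeta_{j,h}=1-h/K$ and by $\zeta_{j,h}=h/K$. Both have norm at most $\sqrt2$. Since $V$ and $-a\chi$ are nonincreasing in every coordinate of $\xi$, we get
\[
2s_j-t_j\ge\psi(t_{j-1})\phi'(s_j)-\tfrac13,\qquad2t_j-s_j\ge-\tfrac13.
\]
Hence $3s_j\ge-1$ and $3t_j\ge\psi(t_{j-1})\phi'(s_j)-1$. If $t_{j-1}\ge1$ and $t_j<1$, then $s_j<3$, so $\phi'(s_j)\ge6$ and $3t_j\ge5$, a contradiction. By induction all $t_j\ge1$, and $\chi=1$.

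For (P3), note that if the coordinates of $\xi$ vanish from position $i$ on, then the $\xi$-gradients of $A$ and $V$ vanish from position $i+1$ on. After seeing query $i$, choose column $i$ of $U$ orthogonal to the earlier columns and to all queries so far. The answer to query $i$ then depends only on the first $i$ columns. After $n/2$ queries, complete $U$ with columns orthogonal to all of them. At these queries $t_j=0$ for $j>m/2$, so $\chi=0$.
\end{proof}

\subsection{Doubling the number of queries}
Let $\sigma=\sigma_i$ and $\omega(w)=\nabla b_i(w)=w/\sqrt{\sigma^2+\|w\|^2}$. Take two triples $(Q_1,V_1,\chi_1)$ and $(Q_2,V_2,\chi_2)$ in $\mathcal G_i$, and two unit vectors $u,u'\in\R^k$. Put
\[
s=10\ip{u}{\omega(w)},\qquad s'=10\ip{u'}{\omega(w')},\qquad\tilde V_1=V_1-\sigma\chi_1\phi(s),\qquad\tilde V_2=V_2-\sigma\chi_2\phi(s').
\]
With $\tilde D=D_i+\bar\phi\sigma$, we have $-\tilde D\le\tilde V_1,\tilde V_2\le0$. The family $\mathcal G_{i+1}$ consists of all triples
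\begin{align*}
Q&=(1-\psi(s-3))\,Q_1+\psi(s-3)\,Q_2,\\
V&=(1-\psi(s-2))\,\tilde V_1-\psi(s-2)\tilde D+\psi(s-4)\,\tilde V_2-\sigma\psi(s-1)\phi(s),\\
\chi&=\psi(s'-1).
\end{align*}
As $s$ increases from $2$ to $5$, the first task is switched off, the quadratic part is exchanged, and the second task is switched on.

\begin{lemma}\label{lem:step}
If $\mathcal G_i$ satisfies (P1)--(P3) and $i<l$, then so does $\mathcal G_{i+1}$.
\end{lemma}

\begin{proof}
Property (P1) is immediate.

\emph{Proof of (P2).} Write $F=Q+V+\beta_{i+1}-a\chi=F^\circ(y,s,s')+b_i(w)+b_i(w')$. We first claim that
\begin{equation}\label{eq:push}
s\le5\ \text{ and }\ \partial_sF^\circ\le-\sigma\quad\Longrightarrow\quad\|\nabla_wF\|\ge\tfrac14,
\end{equation}
and likewise for $s'$ and $w'$. Let $t=s/10\le\frac12$. Then $\nabla_wF=\omega-h(u-t\omega)$ for some $h\ge10\sqrt{1-\|\omega\|^2}$. The component along $u$ is $t-h(1-t^2)$. It is at most $-\frac14$ if $t\le-\frac12$, or if $|t|\le\frac12$ and $h\ge1$. In the remaining case $\|\omega\|^2\ge0.99$, and the component orthogonal to $u$ has norm $(1+ht)\sqrt{\|\omega\|^2-t^2}\ge\frac14$. This proves the claim.

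Now suppose that $\chi<1$, so $s'<2$, and that $\|\nabla F\|<1/5$. In each of the following cases we contradict~\eqref{eq:push}.
\begin{itemize}
\item $s\le2$. As a function of $y$, $F$ equals $Q_1+V_1+\beta_i-\sigma\phi(s)\chi_1$ up to a constant. By (P2) for $\mathcal G_i$ we have $\chi_1=1$. Hence $\partial_sF^\circ\le-6\sigma$.
\item $s\in[2,3]\cup[4,5]$. Here $\partial_sQ=0$. The first three terms of $V$ have a sum that is nonincreasing in $s$, since $-\tilde D\le\tilde V_1$ and $\tilde V_2\le0$. The last term gives $\partial_sF^\circ\le-6\sigma$.
\item $s\in[3,4]$. Here $\nabla_xF=\nabla_xQ$, so (P1) gives $\|x\|\le1$ and $Q\le1$. Therefore
\[
\partial_sQ\le\psi'(s-3)Q_2\le C_\psi\sqrt{\psi(s-3)Q_2}\,\sqrt{Q_2}\le2C_\psi K\le2C_\psi\sigma.
\]
The last term of $V$ again gives $\partial_sF^\circ\le-6\sigma$.
\item $s\ge5$. As in the first case, (P2) for $\mathcal G_i$ gives $\chi_2=1$. Hence $\partial_{s'}F^\circ\le-6\sigma$.
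\end{itemize}

\emph{Proof of (P3).} A uniformly random unit vector $u\in\R^k$ satisfies $\ip{u}{\omega}>1/10$ with probability at most $e^{-k/200}$ whenever $\|\omega\|\le1$ \cite[Lemma~2.2]{Ball}. So for any $2^ln$ points there is a $u$ with $s\le1$ at all of them, and likewise for $u'$. Note also that $\chi_j=0$ implies $\nabla\chi_j=0$, since $\chi_j\ge0$.

Let $M=2^in/2$. Where $s\le1$ and $\chi_1=0$, the values and gradients of $(Q,V)$ are those of $(Q_1,V_1)$. Answer the first $M$ queries accordingly. By (P3) for $\mathcal G_i$, we can choose the first triple so that $\chi_1=0$ at these queries. Then choose $u$ so that $s\le1$ at them.

Where $\chi_2=0$, the values and gradients of $(Q,V)$ are determined by the first triple, by $u$, and by the values and gradients of $(Q_2,V_2)$. Answering the next $M$ queries by this rule defines another deterministic method on $X_i$. Choose the second triple so that $\chi_2=0$ at these queries. Finally, choose $u'$ so that $s'\le1$ at all $2M$ queries. All the answers given are then correct, and $\chi=0$ at every query.
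\end{proof}

\subsection{Smoothness}
\begin{lemma}\label{lem:smooth}
For every triple in $\mathcal G_i$ and $j\in\{2,3,4\}$, we have $\|\nabla^jQ\|\le CK^2m^{2-j}$ and $\|\nabla^j(V+\beta_i)\|\le C$, with $C$ independent of $i$.
\end{lemma}

\begin{proof}
In the step from $i$ to $i+1$, the functions of $s$ and $s'$ that occur have $j$th derivatives of size $O(\sigma_i^{-j})$. The function $\beta_i$ is a sum over disjoint blocks of variables, each term having $j$th derivative $O(m^{1-j})$.

Let $\Lambda_i$ be the supremum of $m^j\|\nabla^j(Q-3K^2\|x\|^2)\|$ over $0\le j\le4$, all points, and all triples in $\mathcal G_i$. Then $\Lambda_0=O(K^2m^2)$. The Leibniz rule gives $\Lambda_{i+1}\le(1+Cm/\sigma_i)\Lambda_i$, and the product of these factors is bounded.

Let $\Theta_i$ be the corresponding supremum of $\|\nabla^jV\|$ over $2\le j\le4$. We have $\Theta_0=O(1)$, because the terms of $V$ involve disjoint pairs of coordinates. By (P1), $\|\nabla V\|^2\le2D_i\Theta_i$ on $\mathcal G_i$. Expand $\nabla^jV$ for a triple in $\mathcal G_{i+1}$ by the Leibniz rule. The terms in which all derivatives fall on $V_1$ or $V_2$ contribute at most $\Theta_i$, because the two cutoffs have disjoint supports.

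The terms that contain $\chi_1$ or $\chi_2$ contribute $O(1/\sigma_i)$ if $i\ge1$. If $i=0$ they contribute $O(1)$, since then $\|\nabla\chi\|=O(m^{-1/2})$ and the higher derivatives of $\chi$ are $O(1/m)$. The remaining terms contribute
\[
O\bigg(\frac{\Theta_i+\sqrt{D_i\Theta_i}}{\sigma_i}+\frac{D_i+\sigma_i}{\sigma_i^2}\bigg).
\]
Since $\sqrt{D_i}/\sigma_i=O(\varrho^i)$ with $\varrho=2\sqrt2/3<1$, we obtain $1+\Theta_{i+1}\le(1+C\varrho^i)(1+\Theta_i)$. This product is bounded as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $l\ge1$, so that $K\le m$. Take $F=Q+V+\beta_l$ for the triple given by (P3), and extend it to $\R^d$ so that it is constant in the unused coordinates. The dimension of $X_l$ is $2n+2lk\le d$ if $C_0$ is large. By (P1), $F(0)-\inf F\le D_l$. By (P2) with $a=0$, the gradient norm is at least $1/5$ at the first $2^ln/2\ge2^{l-1}mK$ queries.

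If a function has $j$th derivatives bounded by $M\rho^{2-j}$ for $j=2,3,4$, then it satisfies Assumption~\ref{asm}(b) with constant $2M\rho^{1-q}$. This follows from $\min\{2,t\}\le2t^\alpha$ for $\alpha\in[0,1]$. Apply this to $Q$ with $\rho=m$, and to $V+\beta_l$ with $\rho=1$. Lemma~\ref{lem:smooth} gives $L=O(K^2)$ and $H=O(1+K^2m^{1-q})=O(1)$.

For $l=0$, omit the factor $1-\psi(\|x\|/m-1)$ from $Q$. Then $Q$ is quadratic and contributes nothing to $H$. The argument for $\|x\|\le m$ in Lemma~\ref{lem:base} now applies to all $x$, and no relation between $K$ and $m$ is needed.
\end{proof}

\appendix
\section{Proofs for Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
Put $a_0=\delta+\frac12H\eta^{q+1}$ and $p(t)=a_0+\pi_u(ts)=a_0+a_1t+a_2t^2+a_3t^3$. By~\eqref{eq:taylor}, $p$ is nonnegative at $\pm1$ and $\pm\frac12$. Thus
\[
|a_1+a_3|\le a_0+a_2,\qquad|a_1+a_3/4|\le2a_0+a_2/2.
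\]
It follows that $|a_3|\le4a_0+2a_2$. For $|t|\le\frac16$ we get $p''(t)\ge2a_2-|a_3|\ge-4a_0$. By~\eqref{eq:taylor}, $p''(t)$ differs from $\nabla^2f(u+ts)[s,s]$ by at most $H\eta^{q+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:probe}]
Let $\xi=(HR^{q-1}+\|\hat B-\nabla^2f(z)\|)/\lambda$. We derive a contradiction when $\xi$ is below a sufficiently small absolute constant. All probes lie within $750R$ of $z$, and none is accepted. So by~\eqref{eq:taylor}, every probe $z+s$ satisfies
\begin{equation}\label{eq:low}
\pi_z(s)\ge-\gamma\lambda(R^2+\|s\|^2)-O(\xi)\lambda R^2.
\end{equation}

\emph{Step 1: the negative part of $\hat B$ is small.} Adding~\eqref{eq:low} for $s=\pm Ru$ gives $\nabla^2f(z)[u,u]\ge-(4\gamma+O(\xi))\lambda$. Hence
\begin{equation}\label{eq:Bclose}
\|B-\nabla^2f(z)\|\le5\gamma\lambda.
\end{equation}

\emph{Step 2: $x$ is close to $z$ in the norm $\|\cdot\|_\lambda$.} Let $s=x-z$. The identity
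\[
\tfrac12\nabla^2f(z)[s,s]=5\pi_z(s)-8\pi_z(s/2)-\tfrac12\pi_z(2s)
\]
can be checked degree by degree. Since $f(x)\le f(z)$, we have $\pi_z(s)\le O(\xi)\lambda R^2$. With~\eqref{eq:low}, the right-hand side is at most $(25\gamma+O(\xi))\lambda R^2$. By~\eqref{eq:Bclose}, $\ip{s}{Bs}\le\lambda R^2$, so $\|s\|_\lambda\le3R$. Consequently $\|a-z\|_\lambda\le5R$ and $\|b-z\|_\lambda\le5R$.

\emph{Step 3: the violation makes $\mathcal T_z$ large.} For either test, the mean value theorem yields a point $y$ of the segment $[a,b]$ with
\[
\ip{v'}{(\nabla^2f(y)-B)v}>\tfrac\lambda8\|v\|_\lambda\|v'\|_\lambda.
\]
For~\eqref{eq:T1} this uses $\ip{v}{Bv}\le\lambda\|v\|_\lambda^2$. Put $\rho=250R$. By~\eqref{eq:taylor} and~\eqref{eq:Bclose},
\[
\mathcal T_z[y-z,h,h']\ge\big(\tfrac18-5\gamma-O(\xi)\big)\lambda\rho^2\ge\tfrac19\lambda\rho^2.
\]
The left-hand side is affine in $y$, so we may take $y\in\{a,b\}$. With $h''=50(y-z)$, we obtain $\|h''\|_\lambda\le\rho$ and $\mathcal T_z[h'',h,h']\ge\frac{50}9\lambda\rho^2$.

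\emph{Step 4: the probes make $\mathcal T_z$ small.} Each of the eight vectors $s=\pm h''\pm h\pm h'$ has $\|s\|_\lambda\le3\rho$. By~\eqref{eq:Bclose}, $\nabla^2f(z)[s,s]\le\lambda\|s\|_\lambda^2\le9\lambda\rho^2$. Applying~\eqref{eq:low} to $s$ and $-s$ bounds the odd part of $\pi_z$:
\[
\tfrac12|\pi_z(s)-\pi_z(-s)|\le\big(\tfrac92+10\gamma+O(\xi)\big)\lambda\rho^2\le5\lambda\rho^2.
\]
By polarization, $\mathcal T_z[h'',h,h']$ is the average of these eight odd parts, each multiplied by the product of its three signs. It is therefore at most $5\lambda\rho^2<\frac{50}9\lambda\rho^2$, which contradicts Step~3.
\end{proof}

\end{document}
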